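# Secretary Ranking with Inconsistent Comparisons and Optimal Sampling of Dense Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

In the secretary ranking problem, $n$ elements arrive in random order, and each must be given a position irrevocably, on the basis of its comparisons with earlier elements. When the comparisons come from a total order, the optimal number of inversions is $\Theta(n^{3/2})$. We allow arbitrary comparisons, which may be noisy or cyclic, and measure the *regret*: the number of violated comparisons in excess of the best offline ranking.

We show that the optimal regret is $n^{5/3}$, up to a factor $O(\log^{4/3}n)$. The algorithm rests on a second result, which determines how many random variables are needed to estimate the optimum of a dense constraint satisfaction problem within $\varepsilon$. For Max-Cut, and for every fixed arity and alphabet, the answer is $\Theta(1/\varepsilon^2)$. The previous upper bound was $O(1/\varepsilon^4)$. For an alphabet of size $q$, the answer is $\tilde\Theta(\log^2 q/\varepsilon^2)$. The proof extends a solution from the sample to the whole instance by a minimax argument, which replaces the usual union bound by a Rademacher average.

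## 1 Introduction

The secretary problem asks how well one can make irrevocable decisions about candidates who arrive in random order and can only be compared with one another; Ferguson [14] recounts its history. Assadi, Balkanski and Paes Leme [6] introduced a version in which every candidate is hired, and the decision is which of $n$ ordered positions to assign. They proved that the optimal expected number of inverted pairs is $\Theta(n^{3/2})$.

Their model assumes that all comparisons agree with a hidden total order. This usually fails in the applications that motivate ranking from comparisons, such as search, recommendation and voting. The standard offline objective is then to violate as few comparisons as possible, which is the feedback arc set problem in tournaments [2].

**Ranking with inconsistent comparisons.** We study the online problem with no assumption on the comparisons. Two new difficulties appear. Very different rankings may have almost the same cost, so the algorithm must commit to one of them early. Also, a ranking that is optimal for the first $k$ arrivals may be overfitted to them.

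The second difficulty is an old question about dense optimization problems. Goldreich, Goldwasser and Ron [16] showed that the maximum cut of an $n$-vertex graph can be estimated within $\varepsilon n^2$ from $\mathrm{poly}(1/\varepsilon)$ random vertices. Alon, Fernandez de la Vega, Kannan and Karpinski [4] obtained $O(\varepsilon^{-4}\log(1/\varepsilon))$ for Boolean constraints of any fixed arity. The logarithm was removed by Rudelson and Vershynin [21] for arity two, and by Mathieu and Schudy [19] in general. To our knowledge the exponent $4$ has not been improved since, while the lower bound is $\Omega(\varepsilon^{-2})$. We close this gap, and use the result to find the correct exponent for ranking.

### 1.1 Our Results and Techniques

**Sampling dense instances.** A dense problem assigns labels from $[q]$ to variables, and its objective is an average of $[0,1]$-valued costs over all $r$-tuples of variables.

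> **Theorem** (Theorems 1 and 2). For fixed $r$ and $q$, the optimum on $O(1/\varepsilon^2)$ random variables is within $\varepsilon$ of the true optimum with probability at least $2/3$. For fixed $r$ and arbitrary $q$, a sample of size $O\big(\varepsilon^{-2}\log^2q\cdot\log^2(\varepsilon^{-1}\log q)\big)$ suffices. Every estimator needs $\Omega(\varepsilon^{-2}\log^2 q)$ variables, already for $r=2$.

The upper bound holds for several objectives simultaneously, so it also covers the part sizes and edge densities of graph partitions. It improves the error in the sampling lemma for the cut norm [4, 9] from $k^{-1/4}$ to $k^{-1/2}$.

The usual argument approximates a solution of the sample from a seed of $1/\varepsilon^2$ variables. A union bound over the labelings of the seed then costs a second factor $1/\varepsilon^2$. We instead ask for a labeling of the whole instance that charges every other variable about as much as the sample's labeling does. This is a convex problem, although the objective is not convex. By the minimax theorem, it is solvable if the sample estimates the average *cost of a best response* against every opposing labeling. That cost is a Lipschitz function of linear forms, and its Rademacher average is $O(k^{-1/2})$.

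**Secretary ranking.**

> **Theorem** (Theorems 3 and 4). For arbitrary comparisons, there is a secretary ranking algorithm with $n$ positions and regret $O(n^{5/3}\log^{4/3}n)$. Every algorithm has regret $\Omega(n^{5/3})$ on some tournament, regardless of the number of positions.

The algorithm uses about $k$ arrivals to learn a scoring rule, by playing the minimax game above with multiplicative weights. It places the remaining elements by score, using the algorithm of [6]. Up to logarithms the regret is $kn+n^2/\sqrt k$. A sampling error of $k^{-1/4}$ in this tradeoff would give only $n^{9/5}$.

The lower bound uses a weighted four-cycle with two incompatible, almost optimal rankings. The first $n^{2/3}$ arrivals do not reveal which one is better. We do not remove the polylogarithmic gap between the two bounds.

### 1.2 Related Work

Sampling algorithms for dense problems go back to [5, 15, 16]. The work closest to our sampling theorem is [21], which uses symmetrization and comparison inequalities to bound the cut norm of a random submatrix up to a constant factor, and [19], which extends a seed labeling greedily in random order. Subsampling theorems for large alphabets, with an unspecified polynomial dependence on $1/\varepsilon$, appear in [1, 7]. They are sometimes quoted with a sample size linear in $\log q$; Theorem 2 shows that $\log^2q$ is necessary.

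Offline, feedback arc set in tournaments is NP-hard [3] and has a polynomial-time approximation scheme [17]. Braverman and Mossel [10] study comparisons corrupted by independent noise. We know of no earlier result on secretary ranking with inconsistent comparisons.

We use standard tools from learning theory: symmetrization and contraction [18, 20], and Maurey's empirical method (see [22]) combined with chaining. Our training procedure is a form of Blackwell approachability [8] followed by online-to-batch conversion [11]. The instance in Theorem 2 combines a dictatorship test with an idea from Feldman's lower bound for uniform convergence [13].

**Organization.** Section 2 gives the definitions. Section 3 proves the sampling bounds, and Section 4 treats secretary ranking. The inequalities we use are collected in Appendix A.

## 2 Problem Setup

Throughout, $q,k,r\ge2$, $\log$ has base $2$, and $\nu(f)$ is the integral of $f$ against a measure $\nu$. The notation $O_r$ hides factors that depend only on $r$. The variables $\xi_i$ and $\xi_{ia}$ are independent uniform signs.

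**Secretary ranking.** Let $V$ be a set of $n$ elements. Placing $u$ before $v$ costs $w(u,v)\in[0,1]$, where $w(u,v)+w(v,u)=1$ for all $u,v$. In a *tournament*, $w(u,v)\in\{0,1\}$ for $u\ne v$.

The elements arrive in uniformly random order $a_1,\dots,a_n$. The algorithm knows $n$. At time $t$ it sees the matrix $(w(a_i,a_j))_{i,j\le t}$ and assigns $a_t$ a free position $\pi(a_t)\in[m]$, where $m\ge n$. Define
$$\mathrm{cost}_w(\pi)=\sum_{\pi(u)<\pi(v)}w(u,v),\qquad \mathrm{OPT}=\min_\pi\mathrm{cost}_w(\pi).$$
The *regret* is $\mathbb E[\mathrm{cost}_w(\pi)]-\mathrm{OPT}$. For a transitive tournament it is the expected number of inversions.

**Proposition 2.1** ([6, Theorem 1]). *There is an online algorithm that places $n$ totally ordered elements, arriving in random order, in $n$ positions with $O(n^{3/2})$ expected inversions.*

**Labeling problems.** A labeling problem consists of a finite set $V$ with uniform distribution $\mu$, an alphabet $[q]$, and symmetric cost functions
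$$W_1,\dots,W_p:(V\times[q])^r\to[0,1].$$
We extend each $W_l$ multilinearly to signed measures, and identify points with point masses.

For a distribution $\nu$ on $V$, let $\mathcal P(\nu)$ be the set of distributions on $V\times[q]$ with marginal $\nu$. We call them *labelings*. The value of a labeling $\rho$ is the vector with coordinates
$$\mathrm{val}_l(\rho)=W_l(\rho,\dots,\rho).$$
When $p=1$ we drop the index and write $\mathrm{opt}(\nu)=\min_{\rho\in\mathcal P(\nu)}\mathrm{val}(\rho)$.

A *sample* $S=(s_1,\dots,s_k)$ consists of independent draws from $\mu$, and $\mu_S$ is its empirical distribution.

Our labelings are fractional. Rounding one independently on $N$ variables changes each expected value by at most $r^2/N$. By Proposition A.1, it changes the whole vector by $O_r(\sqrt{\log(2p)/N})$ in expected maximum norm. For $k\le|V|$, the bounds of Section 3 therefore also hold for ordinary labelings, with the $k$ draws treated as separate variables.

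## 3 Sampling Dense Instances

Define
$$\delta=\sqrt{\frac{\log(pq)}k}\cdot\min\big\{\sqrt q,\ \sqrt{\log q}\,\log k\big\}.$$

**Theorem 1.** *The expected Hausdorff distance, in the maximum norm, between $\mathrm{val}(\mathcal P(\mu))$ and $\mathrm{val}(\mathcal P(\mu_S))$ is $O_r(\delta)$. In particular, for $p=1$,*
$$\mathbb E\,|\mathrm{opt}(\mu_S)-\mathrm{opt}(\mu)|=O_r\!\left(\frac{\min\{\sqrt{q\log q},\ \log q\,\log k\}}{\sqrt k}\right).$$

Markov's inequality gives the sample sizes stated in the introduction. Here are three special cases.

- **Max-Cut.** Take $q=2$ and $W((u,a),(v,b))=1-\mathbf 1[uv\in E,\ a\ne b]$. Then $O(\varepsilon^{-2})$ vertices, and hence $O(\varepsilon^{-4})$ edge queries, suffice.
- **Graph partitions.** The normalized part sizes and edge counts of a partition into $q$ parts are $O(q^2)$ pairwise objectives. With $O(\varepsilon^{-2}q\log q)$ vertices, every partition of the sample has a counterpart in the graph that matches all of them within $\varepsilon$, and conversely.
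- **Cut norm.** Let $U$ be a square matrix with entries in $[-1,1]$. Use labels $(\alpha,\beta)\in\{0,1\}^2$ and the cost $\frac12+\frac14(U(u,v)\alpha\beta'+U(v,u)\alpha'\beta)$. The normalized cut norm is the maximum of $|2\,\mathrm{val}-1|$. So the cut norms of $U$ and $(U(s_i,s_j))_{i,j}$ differ by $O(k^{-1/2})$ in expectation.

### 3.1 Description of the Argument

A *test* is a signed measure $\tau$ on $[p]\times(V\times[q])^{r-1}$. The cost of giving $v$ the label $a$ against $\tau$ is
$$W((v,a),\tau)=\sum_{l,x}\tau(l,x)\,W_l((v,a),x).$$
We extend this linearly in the first argument. The cost of a best response is
$$f_\tau(v)=\min_{a\in[q]}W((v,a),\tau).$$

For a nonnegative measure $\nu$ on $V$, let $\mathcal T(\nu)$ be the set of tests $\tau$ such that the marginal of $|\tau|$ on $V^{r-1}$ is pointwise at most $\nu^{\otimes(r-1)}$. This set is compact, convex and symmetric. The *discrepancy* of the sample is
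$$D(S)=\max_{\tau\in\mathcal T(\mu+\mu_S)}|\mu(f_\tau)-\mu_S(f_\tau)|.$$

Theorem 1 follows from the next two lemmas.

**Lemma 3.1** (Extension). *Let $(\nu,\nu')$ be $(\mu,\mu_S)$ or $(\mu_S,\mu)$. For every $\sigma\in\mathcal P(\nu')$ there is $\rho\in\mathcal P(\nu)$ with $\|\mathrm{val}(\rho)-\mathrm{val}(\sigma)\|_\infty\le D(S)$.*

**Lemma 3.2** (Discrepancy). *$\mathbb E\,D(S)=O_r(\delta)$.*

### 3.2 The Analysis

#### 3.2.1 Extension: Proof of Lemma 3.1

Write $\mathcal T=\mathcal T(\mu+\mu_S)$. For any $\rho\in\mathcal P(\nu)$, telescoping and the symmetry of $W_l$ give
$$\mathrm{val}_l(\rho)-\mathrm{val}_l(\sigma)=W_l\Big(\rho-\sigma,\ \sum_{j=0}^{r-1}\rho^{\otimes j}\otimes\sigma^{\otimes(r-1-j)}\Big).$$
The second argument has marginal
$$\sum_j\nu^{\otimes j}\otimes\nu'^{\otimes(r-1-j)}\le(\mu+\mu_S)^{\otimes(r-1)}.$$
Placed on the index $l$, with either sign, it is therefore a test in $\mathcal T$. Hence
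$$\|\mathrm{val}(\rho)-\mathrm{val}(\sigma)\|_\infty\le\max_{\tau\in\mathcal T}W(\rho-\sigma,\tau).$$

The function $W(\rho-\sigma,\tau)$ is affine in each of $\rho$ and $\tau$, and both range over compact convex sets. For fixed $\tau$, we have $\min_\rho W(\rho,\tau)=\nu(f_\tau)$ and $W(\sigma,\tau)\ge\nu'(f_\tau)$. By the minimax theorem,
$$\min_\rho\max_\tau W(\rho-\sigma,\tau)=\max_\tau\min_\rho W(\rho-\sigma,\tau)\le\max_\tau\big(\nu(f_\tau)-\nu'(f_\tau)\big)\le D(S).\qquad\blacksquare$$

#### 3.2.2 Discrepancy: Proof of Lemma 3.2

We first bound the Rademacher average of best-response costs. The bound does not depend on the number of variables that a test involves.

**Proposition 3.3.** *Let $\lambda$ be a distribution on a finite set $\Omega$, and let $B$ be a finite set with $|B|\ge2$. Fix functions $G_{ia}:\Omega\times B\to[-1,1]$ for $i\in[k]$ and $a\in[q]$, and put $F_i(\tau)=\min_a\tau(G_{ia})$. As $\tau$ ranges over the distributions on $\Omega\times B$ with marginal $\lambda$,*
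$$\mathbb E\max_\tau\sum_{i=1}^k\xi_iF_i(\tau)=O\Big(\sqrt{k\log|B|}\cdot\min\big\{\sqrt q,\ \sqrt{\log q}\,\log k\big\}\Big).$$

*Proof.* The minimum of $q$ coordinates is $1$-Lipschitz in the Euclidean norm. By Proposition A.3, the left side is at most
$$\sqrt2\ \mathbb E\max_\tau\ \tau\Big(\sum_{i,a}\xi_{ia}G_{ia}\Big)=\sqrt2\sum_\omega\lambda(\omega)\ \mathbb E\max_{b\in B}\sum_{i,a}\xi_{ia}G_{ia}(\omega,b).$$
This is $O(\sqrt{kq\log|B|})$ by Proposition A.1, which proves the first bound.

For the second bound, let $\tau^*=\tau^*(\xi)$ be a maximizer. Given $\xi$, draw $(\omega_1,b_1),(\omega_2,b_2),\dots$ independently from $\tau^*$. Every $\tau^*$ has marginal $\lambda$, so the sequence $(\omega_h)$ is independent of $\xi$.

Let $\tau_j$ be the empirical distribution of the first $2^j$ pairs. Proposition A.1, applied conditionally on $\xi$, gives for each $i$
$$\mathbb E\big(F_i(\tau_j)-F_i(\tau^*)\big)^2\le\mathbb E\max_a\big(\tau_j(G_{ia})-\tau^*(G_{ia})\big)^2=O(2^{-j}\log q).\tag{1}$$

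Write $F=(F_1,\dots,F_k)$. Put $x_0=F(\tau_0)$, and $x_j=F(\tau_j)-F(\tau_{j-1})$ for $j\ge1$. By (1), and trivially for $j=0$,
$$\mathbb E\|x_j\|_2^2=O(k\,2^{-j}\log q).$$
The vector $x_j$ is determined by the first $2^j$ pairs. It therefore lies in a set of at most $|B|^{2^j}$ vectors, and this set depends only on $(\omega_h)$. Proposition A.2 yields
$$\mathbb E\langle\xi,x_j\rangle\le\sqrt{2\cdot2^j\ln|B|\cdot\mathbb E\|x_j\|_2^2}=O\big(\sqrt{k\log q\,\log|B|}\big).$$

Sum this over $0\le j\le J=\lceil\log k\rceil$. The remaining term is $\mathbb E\langle\xi,F(\tau^*)-F(\tau_J)\rangle$, which is $O(\sqrt{k\log q})$ by (1). ∎

*Proof of Lemma 3.2.* The set of tests depends on the sample, so we enlarge it before symmetrizing. Let $S'$ be an independent sample of size $k$, and let
$$\mathcal T'=\mathcal T(\mu+\mu_S+\mu_{S'})\supseteq\mathcal T(\mu+\mu_S).$$
Since $\mathbb E\,\mu_{S'}=\mu$, Jensen's inequality gives
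$$\mathbb E\,D(S)\le\frac1k\,\mathbb E\max_{\tau\in\mathcal T'}\Big|\sum_i\big(f_\tau(s_i')-f_\tau(s_i)\big)\Big|.$$

Swapping $s_i$ with $s_i'$ changes neither the joint law of the samples nor the set $\mathcal T'$. We may therefore multiply the $i$-th summand by $\xi_i$, and we get
$$\mathbb E\,D(S)\le\frac2k\,\mathbb E\max_{\tau\in\mathcal T'}\Big|\sum_i\xi_if_\tau(s_i)\Big|\le\frac4k\,\mathbb E\max_{\tau\in\mathcal T'}\sum_i\xi_if_\tau(s_i).$$
The last step uses $0\in\mathcal T'$ and the symmetry of the signs.

Now fix $S$ and $S'$, and take
$$\Omega=V^{r-1},\qquad\lambda=\Big(\frac{\mu+\mu_S+\mu_{S'}}3\Big)^{\otimes(r-1)},\qquad B=\{\pm1\}\times[p]\times[q]^{r-1}.$$
For $\tau\in\mathcal T'$, the signed measure $3^{1-r}\tau$ can be represented by a distribution on $\Omega\times B$ with marginal $\lambda$. Put its positive part on sign $+1$ and its negative part on sign $-1$. Split any unused mass equally between the two signs of one fixed label.

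Apply Proposition 3.3 with
$$G_{ia}\big(\omega,(\pm1,l,\mathbf b)\big)=\pm W_l\big((s_i,a),(\omega,\mathbf b)\big).$$
The function $f_\tau$ is positively homogeneous in $\tau$, and $\log|B|\le r\log(pq)$. Hence $\mathbb E\,D(S)=O(3^r\sqrt r\,\delta)$. ∎

### 3.3 A Matching Lower Bound

For Max-Cut, $\Omega(\varepsilon^{-2})$ vertices are already needed to distinguish complete bipartite graphs whose smaller sides have sizes $n/4$ and $(1/4+\Theta(\varepsilon))n$. The next theorem also captures the dependence on the alphabet.

**Theorem 2.** *Let $r=2$, $p=1$ and $0<\varepsilon\le1/200$. Suppose an algorithm sees only the table of costs among $k$ sampled variables, and on every instance estimates $\mathrm{opt}(\mu)$ within $\varepsilon$ with probability at least $2/3$. Then $k=\Omega(\varepsilon^{-2}\log^2q)$.*

*Proof.* By duplicating labels if necessary, assume $q=2^d$. There are two kinds of variables.

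- A *row* is a pair $(j,A)$ with $j\in[d]$ and $A\in\{\pm1\}^q$. Its label is some $a\in[q]$.
- A *column* is a vector $h\in\{\pm1\}^q$. Its label is read as some $y\in\{\pm1\}^d$.

A row and a column earn the payoff
$$P=y_j\,h(a)+A(a)/8.$$
Their cost, in either order, is $1/2-P/4$. All other pairs cost $1/2$.

Let $\mu_0$ pick a uniform row or a uniform column, each with probability $1/2$. Fix a rational $\gamma\in[192\varepsilon,200\varepsilon]$. For $\alpha\in[q]^d$, obtain $\mu_\alpha$ by multiplying the probability of each row $(j,A)$ by $1+\gamma A(\alpha_j)$.

Replacing each variable by a suitable number of copies makes these distributions uniform, on sets of a common size, without changing the optimum or the law of the observed table. Under each of them, the value of a labeling is $1/2-\mathbb E[P]/8$, where the expectation is over a random row and a random column.

*The optima differ.* Under $\mu_\alpha$, label each row of group $j$ by $\alpha_j$, and label column $h$ by $(h(\alpha_j))_j$. Then $\mathbb E[P]=1+\gamma/8$.

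Under $\mu_0$, fix any labeling and a group $j$, and put $c_a=\mathbb E[y_j\,h(a)]$. The functions $h\mapsto h(a)$ are orthonormal, so $\sum_ac_a^2\le1$. Row $(j,A)$ earns at most $\max_a(c_a+A(a)/8)$. There are two cases.

- If every $c_a\le7/8$, this maximum is at most $1$.
- Otherwise some $c_{a^*}>7/8$, and all other $c_a$ are below $1/2$. The maximum is then always attained at $a^*$, and its mean is $c_{a^*}\le1$.

Thus $\mathbb E[P]\le1$, and $\mathrm{opt}(\mu_0)-\mathrm{opt}(\mu_\alpha)\ge\gamma/64\ge3\varepsilon$.

*The samples are close.* Let $L$ be the likelihood ratio of the mixture $\mathbb E_\alpha\,\mu_\alpha^{\otimes k}$, with $\alpha$ uniform, to $\mu_0^{\otimes k}$. For independent $\alpha,\alpha'$, the number $M$ of coordinates where they agree is $\mathrm{Bin}(d,1/q)$. With $\kappa=k\gamma^2/(2d)$,
$$\mathbb E_0L^2=\mathbb E\Big(1+\frac{\gamma^2M}{2d}\Big)^k\le\mathbb E\,e^{\kappa M}\le\exp\Big(\frac{d(e^\kappa-1)}q\Big).$$

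Suppose $k\le d\ln q/(20\gamma^2)$. Then, by convexity of $x\mapsto q^x$,
$$e^\kappa-1\le q^{1/40}-1\le\sqrt q/20.$$
Since $d/\sqrt q\le1.07$, we get $\mathbb E_0L^2\le1.06$. The total variation distance is at most $\frac12\sqrt{0.06}<1/3$, so the algorithm cannot succeed with probability $2/3$ in both cases. ∎

## 4 Secretary Ranking with Arbitrary Comparisons

**Theorem 3.** *For $m=n$ and arbitrary $w$, there is a secretary ranking algorithm with regret $O(n^{5/3}\log^{4/3}n)$.*

We view ranking as a labeling problem with $r=2$, $p=1$, $q=n$ and
$$W((u,a),(v,b))=\begin{cases}w(u,v)&a<b,\\ 1/2&a=b,\\ w(v,u)&a>b.\end{cases}$$

Given $\rho\in\mathcal P(\mu)$, give each $v$ an independent *score*: a label drawn from $\rho(\cdot\mid v)$, plus a uniform number in $[0,1)$. Diagonal pairs always cost $1/2$, so sorting by score has expected cost $\frac{n^2}2\mathrm{val}(\rho)-\frac n4$. Using an optimal ranking as the labeling shows that $\frac{n^2}2\mathrm{opt}(\mu)-\frac n4\le\mathrm{OPT}$. Therefore
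$$\mathbb E[\text{cost of the score order}]\le\mathrm{OPT}+\frac{n^2}2\big(\mathrm{val}(\rho)-\mathrm{opt}(\mu)\big).\tag{2}$$

### 4.1 Description of the Algorithm

The labeling in Lemma 3.1 depends on the whole instance. An online algorithm needs a rule that labels an element using only its comparisons with the sample. The following procedure learns such a rule for any pairwise labeling problem with $p=1$.

> **Algorithm 1: Training**
>
> **Input:** independent samples $S=(s_1,\dots,s_k)$ and $(z_1,\dots,z_k)$.
>
> 1. Compute $\sigma\in\mathcal P(\mu_S)$ with $\mathrm{val}(\sigma)=\mathrm{opt}(\mu_S)$. Put $\eta=\sqrt{2\ln q/k}$.
> 2. For $t=1,\dots,k$:
>    - For each $i\in[k]$, let $y_t(i,\cdot)$ be the distribution on $[q]$ with $y_t(i,b)\propto\exp\big(\eta\sum_{t'<t}g_{t'}(i,b)\big)$.
>    - Let $\tau_t\in\mathcal P(\mu_S)$ be the law of $(s_i,b)$, where $i$ is uniform and $b\sim y_t(i,\cdot)$.
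>    - Define $\varphi_t(v)$ as the smallest label $a$ minimizing $W((v,a),\tau_t)$.
>    - Set $g_t(i,b)=W\big((z_t,\varphi_t(z_t)),(s_i,b)\big)-W\big(\sigma,(s_i,b)\big)$.
> 3. Output the rule that labels $v$ by $\varphi_t(v)$, for a fresh uniform $t\in[k]$.

Each sample point searches for a label at which the rule charges it more than $\sigma$ does. The next training element best-responds to the labels found.

> **Algorithm 2: Ranking**
>
> 1. Put $k=\lceil n^{2/3}\log^{4/3}n\rceil$. Place the first $2k$ arrivals in positions $1,\dots,2k$.
> 2. Generate two independent samples from these arrivals and run Algorithm 1.
> 3. Score each later arrival by the learned rule. Place it among the remaining positions with the algorithm of Proposition 2.1, comparing elements by score.

We may assume that $n$ is large enough that $2k<n$. Step 2 generates independent uniform draws as follows. When $j$ distinct elements have been drawn so far, repeat a uniform one of them with probability $j/n$, and otherwise take the next unused arrival.

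**Running time.** Only the computation of $\sigma$ is not polynomial. For ranking, the rounding used for (2) shows that $\sigma$ can be taken to be an optimal order of the $k$ draws. Lemma 4.1 below holds for any $\sigma\in\mathcal P(\mu_S)$ that is independent of $z_1,\dots,z_k$. Using the approximation scheme of [17] therefore gives, for every fixed $\beta>0$, a polynomial-time algorithm with expected cost $(1+\beta)\mathrm{OPT}+O(n^{5/3}\log^{4/3}n)$.

### 4.2 The Analysis

Let $\rho_t$ be the law of $(v,\varphi_t(v))$ for $v\sim\mu$. The learned rule is the labeling $\rho=\frac1k\sum_t\rho_t$. We bound separately the loss from training and the loss from assigning positions.

**Lemma 4.1** (Training cost). *$\mathbb E[\mathrm{val}(\rho)-\mathrm{val}(\sigma)]\le3\,\mathbb E\,D(S)+O(\sqrt{\log q/k})$.*

**Lemma 4.2** (Assignment cost). *The expected cost of Algorithm 2 exceeds the expected cost of the score order on $V$ by at most $2kn+O(n^{3/2})$.*

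*Proof of Theorem 3.* Lemma 3.1 gives $\mathrm{val}(\sigma)\le\mathrm{opt}(\mu)+D(S)$. By Lemmas 4.1 and 3.2,
$$\mathbb E\,\mathrm{val}(\rho)\le\mathrm{opt}(\mu)+O\big(\log n\,\log k/\sqrt k\big).$$
By (2) and Lemma 4.2, the regret is
$$O\Big(\frac{n^2\log^2n}{\sqrt k}+kn+n^{3/2}\Big)=O(n^{5/3}\log^{4/3}n).\qquad\blacksquare$$

#### 4.2.1 Training Cost: Proof of Lemma 4.1

Let $e(u)=\max_bW(\rho-\sigma,(u,b))$. By the symmetry of $W$,
$$\mathrm{val}(\rho)-\mathrm{val}(\sigma)=W(\rho-\sigma,\rho)+W(\rho-\sigma,\sigma)\le\mu(e)+\mu_S(e).$$
We have $e=-f_{\sigma-\rho}$ and $\sigma-\rho\in\mathcal T(\mu+\mu_S)$. So $\mu(e)\le\mu_S(e)+D(S)$, and
$$\mathrm{val}(\rho)-\mathrm{val}(\sigma)\le2\mu_S(e)+D(S).\tag{3}$$

It remains to bound $\mu_S(e)$. Condition on $S$ and $\sigma$. Given $z_1,\dots,z_{t-1}$, the mean of $g_t(i,b)$ is $W(\rho_t-\sigma,(s_i,b))$. The average of these conditional means over $t$, maximized over $b$, is $e(s_i)$.

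Apply Proposition A.1 to the corresponding martingale differences, and then apply Proposition A.4. For each $i$ we get
$$\begin{aligned}\mathbb E\,e(s_i)&\le\mathbb E\max_b\frac1k\sum_tg_t(i,b)+O\big(\sqrt{\log q/k}\big)\\&\le\mathbb E\,\frac1k\sum_t\sum_by_t(i,b)\,g_t(i,b)+O\big(\sqrt{\log q/k}\big).\end{aligned}$$

For fixed $t$, the average of the inner sum over $i$ is
$$W\big((z_t,\varphi_t(z_t)),\tau_t\big)-W(\sigma,\tau_t)\le f_{\tau_t}(z_t)-\mu_S(f_{\tau_t}).$$
The element $z_t$ is independent of $\tau_t$. Given the past, the right side therefore has mean $\mu(f_{\tau_t})-\mu_S(f_{\tau_t})\le D(S)$.

Hence $\mathbb E\,\mu_S(e)\le\mathbb E\,D(S)+O(\sqrt{\log q/k})$. Substituting into (3) proves the lemma. ∎

#### 4.2.2 Assignment Cost: Proof of Lemma 4.2

Imagine drawing the scores of all elements of $V$ immediately after training. The first $2k$ arrivals belong to at most $2kn$ pairs, each of cost at most $1$.

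Condition on these arrivals, the training randomness and all the scores. The scores are almost surely distinct, and the remaining elements still arrive in uniformly random order. By Proposition 2.1, the algorithm inverts $O(n^{3/2})$ of their pairs in expectation, relative to the score order. Each inversion raises the cost by at most $1$. ∎

### 4.3 A Nearly Tight Lower Bound

**Theorem 4.** *For every $m\ge n$, every secretary ranking algorithm has regret $\Omega(n^{5/3})$ on some tournament with $n$ elements.*

We construct weighted instances first, and convert them to tournaments at the end. Put
$$N=\lfloor n/4\rfloor,\qquad k=\lceil n^{2/3}\rceil,\qquad d=\lceil n^{2/3}/40\rceil,$$
and assume that $n$ is large. There are four types $V_1,\dots,V_4$, and at most three additional neutral elements. An arc $i\to j$ says that type $i$ should precede type $j$.

- The arcs $1\to2$ and $3\to4$ are *heavy*. A pair costs $0$ in the preferred order and $1$ in the other.
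- The arcs $2\to3$ and $4\to1$ are *light*. A pair costs $1/4$ in the preferred order and $3/4$ in the other.
- Every other pair costs $1/2$ in either order.

In instance $I$, the types have sizes $(N-d,\,N,\,N+d,\,N)$. In instance $I'$, they have sizes $(N+d,\,N,\,N-d,\,N)$. Adding $2$ to each type, modulo $4$, exchanges the two instances.

The next lemma shows that a few misordered pairs are expensive, however the other elements are placed.

**Lemma 4.3.** *In instance $I$, suppose $\pi$ contains $j$ disjoint pairs $(x,y)\in V_1\times V_3$ with $y$ before $x$. Then*
$$\mathrm{cost}_w(\pi)-\mathrm{OPT}\ge\min\{Nd,\ N^2/8,\ Nj/16\}.$$
*The same bound holds in $I'$ for pairs with $x$ before $y$.*

*Proof.* By symmetry it suffices to treat $I$. Choose independent uniform representatives $v_i\in V_i$, and call the order of their types in $\pi$ the *pattern*.

Charge a pattern $|V_i||V_{i'}|$ for each violated heavy arc $i\to i'$, and $|V_i||V_{i'}|/2$ for each violated light arc. Up to an additive constant independent of $\pi$, the cost of $\pi$ is the expected charge. There are three kinds of patterns.

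- Pattern $A=1234$ violates only $4\to1$. Its charge is $N(N-d)/2$.
- Pattern $B=3412$ violates only $2\to3$. Its charge is $N(N+d)/2$.
- Every other pattern is *bad*. It violates a heavy arc or both light arcs, so its charge is at least $N(N-d)$.

Placing the types in blocks in order $A$ is therefore optimal. Since $d\le N/2$,
$$\mathrm{cost}_w(\pi)-\mathrm{OPT}\ge Nd\cdot\Pr[B]+\frac{N^2}4\Pr[\text{bad}].\tag{4}$$

Take a tuple $(v_1,\dots,v_4)$ with pattern $A$, and one of the $j$ pairs $(x,y)$. We produce a bad tuple from them.

- If $x$ is after $v_2$, replace $v_1$ by $x$. The new tuple violates $1\to2$, so it is bad.
- Otherwise $y$ is before $v_2$. Replace $v_3$ by $y$. The new tuple has $3$ before $2$ and $2$ before $4$, so its pattern is neither $A$ nor $B$.

Because the pairs are disjoint, each bad tuple arises in at most $|V_1|+|V_3|=2N$ ways. Thus $\Pr[\text{bad}]\ge\frac j{2N}\Pr[A]$.

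Apply this bound to half of the last term in (4). The regret is then at least
$$Nd\cdot\Pr[B]+\frac{N^2}8\Pr[\text{bad}]+\frac{Nj}{16}\Pr[A].$$
The three probabilities sum to $1$, which proves the lemma. ∎

**Lemma 4.4.** *The sequences of types of the first $k$ arrivals in $I$ and $I'$ have total variation distance at most $1/4$.*

*Proof.* Fix a history of $t<k$ types. The two laws of the next type differ only on types $1$ and $3$, by $2d/(n-t)$ on each. Their KL divergence is at most their $\chi^2$ divergence, which is at most
$$\frac{8d^2}{(n-t)(N-d-k)}\le\frac{128d^2}{n^2}.$$
By the chain rule, the total divergence is at most $128kd^2/n^2=0.08+o(1)$. Pinsker's inequality bounds the total variation distance by $0.2+o(1)$. ∎

*Proof of Theorem 4.* From either weighted instance, form a random tournament $T$ by orienting the pairs independently, so that $\mathbb E\,T(u,v)=w(u,v)$. Run the algorithm on $T$.

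Given the types of the first $k$ arrivals, the comparisons among them have the same law in both instances. Lemma 4.4 therefore applies to the joint law of these types and the algorithm's first $k$ placements.

Let $j=\lfloor k/16\rfloor$. By Chebyshev's inequality, with probability $1-o(1)$ the first $k$ arrivals include at least $2j$ elements of each of types $1$ and $3$. In that case, pair the first $2j$ of each type in arrival order.

Let $\mathcal E$ be the event that these pairs exist and at least $j$ of them have their type-$3$ element placed first. Define $\mathcal E'$ in the same way for type $1$. Whenever the pairs exist, one of the two events occurs. Hence
$$\Pr_I[\mathcal E]+\Pr_{I'}[\mathcal E']\ge\Pr_I[\mathcal E]+\Pr_I[\mathcal E']-\frac14\ge\frac34-o(1).$$
In one of the instances, the corresponding event has probability at least $1/4$. By Lemma 4.3, the expected regret in that instance, measured with $w$, is $\Omega(n^{5/3})$.

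Finally, Proposition A.1, applied to the $n!$ orders, gives
$$\mathbb E\max_\pi|\mathrm{cost}_T(\pi)-\mathrm{cost}_w(\pi)|=O\big(n^{3/2}\sqrt{\log n}\big)=o(n^{5/3}).$$
So the expected regret measured with $T$ is also $\Omega(n^{5/3})$. Some fixed tournament attains at least this expectation. ∎

## A Useful Inequalities

**Proposition A.1** (Maximal inequality). *Suppose each of $X_1,\dots,X_M$ is a sum of $N$ martingale differences bounded by $c$ in absolute value. Then*
$$\mathbb E\max_lX_l^2=O\big(c^2N\log(2M)\big),\qquad\mathbb E\max_l|X_l|=O\big(c\sqrt{N\log(2M)}\big).$$

*Proof.* The Azuma–Hoeffding inequality and a union bound give
$$\Pr[\max_lX_l^2>x]\le\min\{1,\ 2Me^{-x/(2c^2N)}\}.$$
Integrate over $x$ for the first bound, and apply Jensen's inequality for the second. ∎

**Proposition A.2** (Selecting from a finite set). *Let $\mathcal X\subset\mathbb R^k$ be a random set of at most $M$ vectors, independent of $\xi$. Let $x\in\mathcal X$ be chosen arbitrarily, possibly depending on $\xi$. Then*
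$$\mathbb E\langle\xi,x\rangle\le\sqrt{2\ln M\cdot\mathbb E\|x\|_2^2}.$$

*Proof.* For fixed $x'$ and $\theta>0$, we have $\mathbb E\exp(\theta\langle\xi,x'\rangle-\theta^2\|x'\|_2^2/2)\le1$. Summing over $x'\in\mathcal X$ and using Jensen's inequality gives
$$\theta\,\mathbb E\langle\xi,x\rangle-\frac{\theta^2}2\,\mathbb E\|x\|_2^2\le\ln M.$$
Optimize over $\theta$. ∎

**Proposition A.3** (Vector contraction [20]). *Let $h:\mathbb R^q\to\mathbb R$ be $1$-Lipschitz in the Euclidean norm, and let $\mathcal G\subset\mathbb R^{k\times q}$ be bounded. Then*
$$\mathbb E\sup_{g\in\mathcal G}\sum_i\xi_i\,h(g_{i1},\dots,g_{iq})\le\sqrt2\ \mathbb E\sup_{g\in\mathcal G}\sum_{i,a}\xi_{ia}g_{ia}.$$

**Proposition A.4** (Multiplicative weights [12, Theorem 2.2]). *Let $g_1,\dots,g_k\in[-1,1]^q$ be arbitrary, and let $\eta=\sqrt{2\ln q/k}$. If $y_t$ is the distribution on $[q]$ with $y_t(b)\propto\exp(\eta\sum_{t'<t}g_{t'}(b))$, then*
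$$\max_b\sum_tg_t(b)\le\sum_t\langle y_t,g_t\rangle+\sqrt{2k\ln q}.$$
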